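\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Om{\Omega}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\title{A counterexample to P\'olya's inequality on minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that P\'olya's inequality $\la_k|\Om|\ge4\pi k$ fails, by a fixed factor and for all large $k$, among plane domains with three sheets and among domains of smooth algebraic curves in $\C^2$. This disproves the extension of P\'olya's conjecture to minimal submanifolds proposed by Cheng and Yang. We also prove that the Berezin--Li--Yau inequality keeps its sharp constant on every complex curve, even in the presence of arbitrary Aharonov--Bohm fluxes. The counterexample is obtained by branching a disc over a hexagonal lattice.
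\end{abstract}
\maketitle

\section{Introduction and statement of the main results}
Our starting point is the shape optimization problem
\begin{equation}\label{pb}
\la_k^*=\inf\left\{\la_k(\Om),\;\Om\subset\R^2,\;|\Om|=1\right\},
\end{equation}
for the $k^{th}$ eigenvalue of the Dirichlet Laplacian. Quasi-open minimizers exist by \cite{b,mp}, and the surgery of Bucur and Mazzoleni \cite{bm} allows one to control the perimeter and the diameter of the competitors as well. The central open question is the behaviour of \eqref{pb} for large $k$. By \cite{ce}, the relation $\la_k^*\sim4\pi k$ is equivalent to P\'olya's conjecture
\begin{equation}\label{polya}
\la_k(\Om)|\Om|\ge4\pi k ,
\end{equation}
which is known for instance for tiling domains \cite{p} and for the disc \cite{flps} (see the survey \cite{k}). For general plane sets one has its averaged form, due to Berezin \cite{be} and to Li and Yau \cite{ly},
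\begin{equation}\label{ly}
\big(\la_1(\Om)+\dots+\la_k(\Om)\big)|\Om|\ge2\pi k^2 .
\end{equation}

Many sharp Euclidean inequalities remain true, with the same constants, on minimal submanifolds. This is the case for the heat kernel bound \cite{cly}, for Yang's universal inequality \cite{ehi} and, in codimension at most two, for the isoperimetric inequality \cite{br}. Cheng and Yang \cite{cy} conjectured that the same holds for \eqref{polya} and \eqref{ly}, and proved \eqref{ly} on minimal surfaces with $4\pi/\sqrt6$ in place of $2\pi$. The Fourier transform, on which \cite{be,ly} rely, is not available there.

A parallel question concerns Aharonov--Bohm operators, that is, magnetic Laplacians whose field vanishes in the domain. For a single flux, Frank and Hansson \cite{fh} proved \eqref{ly} with a weaker constant and gave numerical evidence for the Euclidean ones, and \eqref{polya} was proved in \cite{flps2} for a disc with a flux at its centre. For a constant nonzero field, \eqref{ly} is true \cite{elv} and \eqref{polya} is false \cite{flw}.

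In this paper we decide both inequalities for complex curves, that is, for Riemann surfaces holomorphically immersed in some $\C^p$, with the induced metric. These are minimal surfaces. For $p=1$ they are flat, and they are just plane domains which are allowed to overlap themselves. Our main result is the following.

\begin{theorem}\label{main}
\begin{enumerate}
\item For every sufficiently large $k$ there is a smooth bounded domain $\Om$ of a nonsingular algebraic curve in $\C^2$ such that
\[
|\Om|=1,\qquad \mathrm{Per}(\Om)\le7,\qquad \la_k(\Om)\le0.99\cdot4\pi k .
\]
There is also a smooth, connected, three-sheeted plane domain with these properties.
\item Inequality \eqref{ly} holds for all $k$ on every complex curve of finite area.
\end{enumerate}
\end{theorem}

A nonsingular algebraic curve is a complete, embedded, area minimizing surface in $\R^4$, so the first assertion disproves the conjecture of \cite{cy} on individual eigenvalues. It also shows that \eqref{polya} is not a formal consequence of \eqref{ly} and of the other inequalities recalled above. We do not settle \eqref{polya} for subsets of the plane. What follows for them is that a proof valid for all domains has to use the fact that the domain is embedded, and not merely immersed.

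The two assertions are proved separately, in Theorems \ref{bly} and \ref{counter}, and both have a magnetic version. Theorem \ref{bly} gives \eqref{ly} for any number of Aharonov--Bohm fluxes, while Corollary \ref{ab} shows that \eqref{polya} fails in a disc with finitely many fluxes equal to $1/3$. The lower bound comes from the commutator sum rules of Harrell and Stubbe \cite{hs}, to which we add one inequality. For the counterexample, we observe that a lattice of branch points imitates a constant magnetic field and produces a Landau level, as in \cite{flw}. Here the level lies, to first order, exactly on the threshold of \eqref{polya}, and a corrector of the kind used in periodic homogenization pushes it below.

\section{The spectrum of the Dirichlet Laplacian on a complex curve}
Let $\Om$ be a Riemann surface, possibly disconnected, with the metric induced by a holomorphic immersion $(x_1+ix_2,\dots,x_{2p-1}+ix_{2p})$ into $\C^p$. We assume that its area $|\Om|$ is finite. Let $A$ be a smooth real $1$-form on $\Om$ with $dA=0$, and set $\nabla_A=\nabla-iA$. We define
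\begin{equation}\label{minmax}
\la_k(\Om,A):=\inf_{S_k}\max_{u\in S_k\setminus\{0\}}\frac{\int_\Om|\nabla_Au|^2}{\int_\Om|u|^2},\qquad \la_k(\Om):=\la_k(\Om,0),
\end{equation}
where $S_k$ runs over the $k$-dimensional subspaces of $C^\infty_c(\Om;\C)$. Aharonov--Bohm operators correspond to $\Om\subset\C$, the poles being removed from $\Om$.

We call $(\Om,A)$ \emph{regular} if it is the restriction of such a pair to a smooth relatively compact open subset. In this case the numbers $\la_j=\la_j(\Om,A)$ are positive and are the Dirichlet eigenvalues of $H=\nabla_A^*\nabla_A$. We denote by $(u_j)$ an orthonormal basis of eigenfunctions. Weyl's law gives
\begin{equation}\label{weyl}
\Phi(a):=\frac1{a^2}\sum_j(a-\la_j)_+\longrightarrow\frac{|\Om|}{8\pi}\qquad\text{as }a\to\infty .
\end{equation}

The coordinates $x_r$ are harmonic on $\Om$, and for every tangent vector $V$
\begin{equation}\label{frame}
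\sum_r|\nabla x_r\cdot V|^2=|V|^2,\qquad \sum_r|\nabla x_r|^2=2 .
\end{equation}
We write $(\cdot,\cdot)$ for the $L^2$ product, and we set
\[
P_ru:=\nabla x_r\cdot\nabla_Au,\qquad m_{ij}:=\sum_r|(P_ru_j,u_i)|^2 .
\]
In the next lemma the two identities are classical \cite{hs,ehi}. The inequality is the point where we use the complex structure and the condition $dA=0$.

\begin{lemma}\label{rules}
Let $(\Om,A)$ be regular. Then $m_{ij}=m_{ji}$, we have $m_{ij}=0$ when $\la_i=\la_j$, and for every $j$
\begin{equation}\label{sum}
\sum_{i:\,\la_i\ne\la_j}\frac{m_{ij}}{\la_i-\la_j}=\frac12,\qquad\sum_im_{ij}=\la_j,\qquad\sum_i\frac{m_{ij}}{\la_i}\le1 .
\end{equation}
\end{lemma}
\begin{proof}
As $x_r$ is harmonic, $(H-\la_j)(x_ru_j)=-2P_ru_j$. Hence $2(P_ru_j,u_i)=(\la_j-\la_i)(x_ru_j,u_i)$, which gives the first two claims. Moreover
\[
\sum_i(\la_i-\la_j)|(x_ru_j,u_i)|^2=-\int_\Om x_r\nabla x_r\cdot\nabla|u_j|^2=\int_\Om|\nabla x_r|^2|u_j|^2 .
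\]
Summing over $r$ we obtain the first identity. The second one follows from Parseval's formula and \eqref{frame}.

Let $J$ be the rotation by $\pi/2$ in the tangent planes and $d_A=d-iA\wedge$. Since $dA=0$, we have $d(u\,\overline{d_Av})=d_Au\wedge\overline{d_Av}$. By Stokes' formula, $(\nabla_Au_i,J\nabla_Au_l)=0$ for all $i,l$. Thus the vector fields
\[
\la_i^{-1/2}\nabla_Au_i,\qquad\la_i^{-1/2}J\nabla_Au_i\qquad(i\ge1)
\]
form together an orthonormal system. We apply Bessel's inequality to $u_j\nabla x_r$ and sum over $r$. By the Cauchy--Riemann equations, $J$ permutes the fields $\nabla x_r$ up to sign, so the two halves of the system give the same contribution. We get $2\sum_im_{ij}/\la_i\le\sum_r\int|\nabla x_r|^2|u_j|^2=2$.
\end{proof}

\section{Control of the sums of eigenvalues}
The idea is to express $\Phi(a)$ through the defects in the inequality of Lemma \ref{rules}. A single series with nonnegative terms then bounds $\Phi(a)$ from above and the limit \eqref{weyl} from below.

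\begin{theorem}\label{bly}
Let $\Om$ be a complex curve of finite area and $A$ a smooth closed real $1$-form on it. Then, for all $a>0$ and $k\ge1$,
\[
\sum_j\big(a-\la_j(\Om,A)\big)_+\le\frac{|\Om|}{8\pi}\,a^2,\qquad\sum_{j=1}^k\la_j(\Om,A)\ge\frac{2\pi k^2}{|\Om|}.
\]
\end{theorem}
\begin{proof}
The second inequality follows from the first one with $a=4\pi k/|\Om|$. By \eqref{minmax}, the eigenvalues of an exhaustion of $\Om$ converge to those of $\Om$, so we may assume that $(\Om,A)$ is regular. Set $t_j=1/\la_j$. By \eqref{sum},
\[
\beta_j:=\sum_im_{ij}(t_j-t_i)=1-\sum_im_{ij}t_i\ge0 .
\]
Below, $\sum'$ is the sum over the pairs $(i,j)$ with $\la_j<\la_i$.

\noindent{\it Step 1.} An identity for $\Phi(a)$. Let $g\in C^1(0,\infty)$ and $w:(0,\infty)\to\R$ vanish for large arguments. The identities in \eqref{sum} and the symmetry of $m_{ij}$ give
\begin{align}
\frac12\sum_j\big(g(\la_j)+\la_jg'(\la_j)\big)&=\sum\nolimits'm_{ij}\Big(\frac{g'(\la_j)+g'(\la_i)}2+\frac{g(\la_j)-g(\la_i)}{\la_i-\la_j}\Big),\label{g}\\
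\sum_jw(\la_j)\beta_j&=\sum\nolimits'm_{ij}\big(w(\la_j)-w(\la_i)\big)(t_j-t_i).\label{w}
\end{align}
All series converge absolutely, since only finitely many $j$ are involved. With $\alpha=1/a$, we choose
\[
g(\la)=\frac{(1-\alpha\la)_+^2}{\la},\qquad w(\la)=\frac12\Big(\frac1\la-\alpha\Big)_+,
\]
and we add \eqref{g} and \eqref{w}. The left hand side of \eqref{g} is $-\Phi(a)$. The total coefficient of $m_{ij}$ vanishes if $a<\la_j$. If $\la_i\le a$, it equals $-\frac12(t_j-t_i)^2+\frac12(t_j-t_i)^2=0$. If $\la_j\le a<\la_i$, it equals
\[
-\frac{t_j^2-\alpha^2}2+\frac{(t_j-\alpha)^2t_i}{t_j-t_i}+\frac{(t_j-\alpha)(t_j-t_i)}2=-\frac{(t_j-\alpha)(\alpha-t_i)(t_j+t_i)}{2(t_j-t_i)}=:-R_{ij}.
\]
Therefore
\begin{equation}\label{id}
\Phi(a)=\frac12\sum_{\la_j\le a}(t_j-\alpha)\beta_j+\sum_{\la_j\le a<\la_i}m_{ij}R_{ij},
\end{equation}
and every term on the right is nonnegative.

\noindent{\it Step 2.} The upper bound. Put $P=t_j-\alpha\ge0$ and $Q=\alpha-t_i\in(0,\alpha)$. Then
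\[
PQ(2\alpha+P-Q)\le\alpha(2PQ+P^2)\le\alpha(P+Q)^2,
\]
that is, $R_{ij}\le\frac\alpha2(t_j-t_i)$. Using \eqref{w} with $w=1_{(0,a]}$, we see that the last sum in \eqref{id} is at most $\frac\alpha2\sum_{\la_j\le a}\beta_j$. Hence
\[
\Phi(a)\le\frac12\sum_{\la_j\le a}t_j\beta_j .
\]

\noindent{\it Step 3.} Conclusion. For $b>a$, identity \eqref{id} at the level $b$ gives $\Phi(b)\ge\frac12\sum_{\la_j\le a}(t_j-1/b)\beta_j$. Letting $b\to\infty$ and using \eqref{weyl} and Step 2, we get $\Phi(a)\le|\Om|/8\pi$.
\end{proof}

\begin{remark}
If a minimal surface $X$ has a single valued conjugate $X^*$, then it is isometric to the complex curve $(X+iX^*)/\sqrt2$. Thus Theorem \ref{bly} holds on all such surfaces, in particular on all simply connected minimal surfaces in any codimension. Our argument does not cover the case of a multivalued conjugate.
\end{remark}

\section{Lowering the spectrum by branching}
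We first fix the notation. Let $\zeta=e^{i\pi/3}$, and let $\Gamma=\ell(\Z+\zeta\Z)$ be the hexagonal lattice whose cell has area $\pi/3$, so that $\ell^2=2\pi/(3\sqrt3)$. Its nonzero points lie on concentric hexagons. The $n^{th}$ hexagon carries $6n$ points, of modulus at least $\sqrt3n\ell/2$.

We denote by $\av{b}$ the mean of a $\Gamma$-periodic function $b$, and we write its Fourier series as
\[
b=\sum_{\mu\in3\Gamma}\widehat b(\mu)e_\mu,\qquad e_\mu(z)=e^{\mu\bar z-\bar\mu z}.
\]
With $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$, we have $\partial e_\mu=-\bar\mu e_\mu$ and $\bar\partial e_\mu=\mu e_\mu$. Let $\Gamma_1$ be the set of the six shortest nonzero frequencies. They satisfy
\begin{equation}\label{s1}
|\mu|^2=s_1:=2\sqrt3\,\pi\in(10.88,10.89),\qquad e^{-s_1/2}<0.00434 .
\end{equation}

Grouping the factors six by six, the Weierstrass function of $\Gamma$ reads
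\[
\sigma(z)=zS(z),\qquad S(z)=\prod_\omega\big(1-z^6/\omega^6\big),
\]
where $\omega$ runs over $\Gamma\setminus\{0\}$ modulo multiplication by $\zeta$. By symmetry and Legendre's relation, $\sigma(z+\omega)=\pm e^{3\bar\omega(z+\omega/2)}\sigma(z)$ for $\omega\in\Gamma$. Hence
\[
h_0(z):=\big(3|\sigma(z)|^2\big)^{1/3}e^{-|z|^2}
\]
is periodic and invariant under $z\mapsto\zeta z$. We set
\[
h:=\av{h_0^{-1/2}}^2\,h_0,\qquad h_*:=\max h,\qquad\varphi:=h^{-1/2}-1,\qquad\chi:=\sum_{\mu\ne0}\frac{\widehat\varphi(\mu)}{\bar\mu}\,e_\mu .
\]
Then $\av\varphi=0$, $\partial\chi=-\varphi$ and $\chi(\zeta z)=\zeta\chi(z)$. The singularities of $\varphi$ are of order $|z|^{-1/3}$, so $\chi\in W^{1,4}_{loc}$. In particular $\chi$ is bounded, and it is smooth outside $\Gamma$.

Finally, let $D=\bar z/2-\partial$ and $D^*=z/2+\bar\partial$. Given a polynomial $f(z)$, we set
\begin{equation}\label{psi}
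\psi_0:=fe^{-|z|^2/2},\qquad\psi_j:=D^j\psi_0,\qquad\psi:=\psi_0+\chi\psi_1 .
\end{equation}
Since $D^*\psi_0=0$ and $[D^*,D]=1$, we have $D^*\psi_j=j\psi_{j-1}$.

Let us explain the construction. On the three-sheeted surface $y^3=\sigma(z)$, the function $\bar y\,e^{-|z|^2/2}\psi$ has Rayleigh quotient $4\int h|D\psi|^2/\int h|\psi|^2$. There are $1/\pi$ independent functions $\psi_0$ per unit area, so the threshold in \eqref{polya} is the value $4$. The corrector $\chi$ is chosen so that
\begin{equation}\label{Dpsi}
\sqrt h\,D\psi=\psi_1+\sqrt h\,\chi\psi_2 .
\end{equation}
Since $\chi$ is small, one expects a quotient close to $4/\av h$, and $\av h>1$ by Jensen's inequality. The next three lemmas show that this gain exceeds the errors.

\begin{lemma}\label{weight}
We have $\widehat\varphi(\mu)\ge0$ for all $\mu$, and
\[
\av h\ge1.0444,\qquad h_*\le1.25,\qquad h_*\av{\varphi^2}\le0.18^2 .
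\]
\end{lemma}
\begin{proof}
We have $\partial\bar\partial\log h=\frac\pi3\sum_{\omega\in\Gamma}\delta_\omega-1=\sum_{\mu\ne0}e_\mu$. So $h^{-1/2}$ is a positive multiple of $e^{G/2}$, where $G=\sum_{\mu\ne0}|\mu|^{-2}e_\mu$. All powers of $G$ are in $L^2_{loc}$ and have nonnegative Fourier coefficients. Since $e^{|G|/2}$ is locally integrable, the first claim follows.

We compute the means on the hexagonal cell centred at $0$, whose inradius is $\ell/2$ and whose circumradius is $\ell/\sqrt3$. With $t=3|z|^2$,
\[
h_0=t^{1/3}e^{-t/3}|S|^{2/3}.
\]
The inscribed disc is $\{t<t_0\}$, where $t_0=\pi/(2\sqrt3)=0.906899\ldots$, and on it the normalized area has radial part $dt$. Counting the points hexagon by hexagon, we find $\sum_\omega(\ell/|\omega|)^6\le1+\frac{64}{27}\sum_{n\ge2}n^{-5}<1.09$. Hence $|\log|S||\le1.09\,q/(1-q)$, with $q=|z/\ell|^6$. This gives
\[
\tfrac23\big|\log|S|\big|\le0.012\ \text{ on the disc},\qquad\tfrac23\big|\log|S|\big|\le0.028\ \text{ on the cell}.
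\]
In particular $h_0\le e^{-1/3+0.028}\le0.737$ everywhere. In the corners, that is, in the cell minus the disc, we have $t_0\le t\le4t_0/3$, and so
\begin{equation}\label{corner}
1.164\le h_0^{-1/2}\le1.202 .
\end{equation}

On the circles $\{t=\mathrm{const}\}$ of the disc, $\log|S|$ has mean zero. By convexity, for $|r|\le1$ the mean of $|S|^{2r/3}$ on them lies between $1$ and $\cosh0.012<1.0001$. Thus the disc contributes to $\av{h_0^r}$ an amount between $I_r$ and $1.0001\,I_r$, where
\[
I_r=\int_0^{t_0}t^{r/3}e^{-rt/3}\,dt=t_0^{1+r/3}\sum_{n\ge0}\frac{(-rt_0/3)^n}{n!\,(n+1+r/3)} .
\]
Six terms of the series give, with errors less than $2\cdot10^{-5}$,
\[
I_1=0.55580,\qquad I_{-1/2}=1.18601,\qquad I_{-1}=1.59264 .
\]
Together with \eqref{corner} this yields $\av{h_0^{-1/2}}\le1.3$, so that $h_*\le1.3^2\cdot0.737\le1.25$. Next,
\[
\av{(h_0^{-1/2}-1.3)^2}\le1.0001\,I_{-1}-2.6\,I_{-1/2}+1.69\,t_0+0.136^2(1-t_0)\le0.0438 .
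\]
The quantity $h_*\av{\varphi^2}$ is $\max h_0$ times the variance of $h_0^{-1/2}$, so it is at most $0.737\cdot0.0438\le0.18^2$.

Finally, let $\kappa$ be the mean of $h_0^{-1/2}$ over the corners. By Jensen's inequality,
\[
\av h\ge(0.5557+0.0931\,\kappa^{-2})(1.1859+0.0931\,\kappa)^2 .
\]
The right hand side decreases as long as $0.5557\,\kappa^3<1.1859$, hence on the range \eqref{corner}. At $\kappa=1.202$ it exceeds $1.0444$.
\end{proof}

The formulas in the following lemma are standard in the theory of Landau levels. We include the proof because the asymmetry in \eqref{theta} is essential for us.

\begin{lemma}\label{landau}
Assume that $\int|\psi_0|^2=1$. Set $F_{jl}(\mu)=\int e_\mu\psi_j\overline{\psi_l}$, $F=F_{00}$ and $s=|\mu|^2$. Then
\[
F_{10}=-\bar\mu F,\qquad F_{11}=(1-s)F,\qquad F_{21}=\bar\mu(s-2)F,\qquad F_{22}=(s^2-4s+2)F .
\]
Moreover $|F(\mu)|\le e^{-s/2}$, and
\begin{equation}\label{theta}
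-6\le\Theta:=e^{s_1/2}\sum_{\mu\in\Gamma_1}F(\mu)\le3 .
\end{equation}
\end{lemma}
\begin{proof}
We have
\[
\partial(\psi_j\overline{\psi_l})=l\psi_j\overline{\psi_{l-1}}-\psi_{j+1}\overline{\psi_l},\qquad\bar\partial(\psi_j\overline{\psi_l})=j\psi_{j-1}\overline{\psi_l}-\psi_j\overline{\psi_{l+1}} .
\]
Integration against $e_\mu$ gives $F_{j+1,l}=lF_{j,l-1}-\bar\mu F_{jl}$ and $F_{j,l+1}=jF_{j-1,l}+\mu F_{jl}$, whence the four formulas.

We now work in the Fock space of entire functions with weight $e^{-|z|^2}$, where $\|f\|=1$. The operators $U_\mu f(z)=e^{-\bar\mu z-|\mu|^2/2}f(z+\mu)$ are unitary, and $U_\mu U_\nu=e^{-i\im(\mu\bar\nu)}U_{\mu+\nu}$. The adjoint of the multiplication by $e^{\bar\mu z}$ is the translation by $\mu$, so that
\[
F(\mu)=(e^{-\bar\mu z}f,e^{\bar\mu z}f)=e^{-s/2}(U_\mu f,f).
\]
This gives the bound on $|F|$ and the lower bound on the real number $\Theta$. Take $\mu\in\Gamma_1$ and $\nu=\zeta\mu$. Then $\Gamma_1=\{\pm\mu,\pm\nu,\pm(\nu-\mu)\}$ and $|\im(\mu\bar\nu)|=3\pi$. Hence $U_\mu^*U_\nu=-U_{\nu-\mu}$, and
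\[
0\le\|f-U_\mu f-U_\nu f\|^2=3-\Theta.\qedhere
\]
\end{proof}

\begin{lemma}\label{form}
Let $\theta=0.985$. For every polynomial $f$, the function $\psi$ in \eqref{psi} satisfies
\[
\mathcal Q(\psi):=\int_\C h\big(|D\psi|^2-\theta|\psi|^2\big)\le-5\cdot10^{-4}\int_\C|\psi_0|^2 .
\]
\end{lemma}
\begin{proof}
Normalize $\int|\psi_0|^2=1$, so that $\int|\psi_1|^2=1$ as well. By \eqref{Dpsi},
\[
\mathcal Q(\psi)=1+\int\Big[-\theta h|\psi_0|^2+2\re\Big(\chi\big(\sqrt h\,\psi_2\overline{\psi_1}-\theta h\,\psi_1\overline{\psi_0}\big)\Big)+h|\chi|^2\big(|\psi_2|^2-\theta|\psi_1|^2\big)\Big].
\]
We expand the periodic coefficients in Fourier series and use Lemma \ref{landau}. This gives $\mathcal Q(\psi)=1+\re\sum_\mu c(\mu)F(\mu)$, where, with $s=|\mu|^2$ and $g_s=(s-2)\sqrt h+\theta h$,
\begin{equation}\label{c}
c(\mu)=-\theta\,\widehat h(\mu)+2\bar\mu\,\widehat{g_s\chi}(\mu)+\big(s^2-4s+2+\theta(s-1)\big)\widehat{h|\chi|^2}(\mu).
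\end{equation}
By Parseval's formula $s_1\av{|\chi|^2}\le\av{\varphi^2}$. So Lemma \ref{weight} gives
\begin{equation}\label{chi}
h_*\av{|\chi|^2}\le0.003,\qquad\sqrt{h_*}\le1.12 .
\end{equation}
We estimate the frequencies in three groups.

\noindent{\it Step 1.} The zero frequency. Since $F(0)=1$, it contributes, together with the constant term,
\[
1+c(0)=1-\theta\av h+(2-\theta)\av{h|\chi|^2}\le1-0.985\cdot1.0444+1.015\cdot0.003\le-0.0256 .
\]

\noindent{\it Step 2.} The frequencies in $\Gamma_1$. By rotational symmetry, $c$ takes a single value $c_1$ on $\Gamma_1$. Put $\delta=(\av{\varphi^2}/6)^{1/2}$, so that $\sqrt{h_*}\,\delta\le0.0735$. We claim that if $g$ is periodic, invariant under $z\mapsto\zeta z$, and $0\le g\le M$, then
\begin{equation}\label{claim}
\re\widehat{g\varphi}(\mu)\ \text{ and }\ \re\big(\bar\mu\,\widehat{g\chi}(\mu)\big)\ \text{ belong to }\ [-M\delta/2,\,M\delta]\qquad(\mu\in\Gamma_1).
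\end{equation}
Indeed, write $g=M/2+(g-M/2)$. In both cases the constant part contributes $\frac M2\widehat\varphi(\mu)$. This lies in $[0,M\delta/2]$, by Lemma \ref{weight} and by Bessel's inequality applied to six coefficients of equal modulus. The same application of Bessel's inequality shows that the other part contributes at most $M\delta/2$ in modulus.

We apply \eqref{claim} to the first term in \eqref{c}, by means of $1-h=(h+\sqrt h)\varphi$, and to the second term. As for the third one,
\[
\widehat{h|\chi|^2}(\mu)=\av{h|\chi|^2E},\qquad E=\frac16\sum_{\nu\in\Gamma_1}e_\nu=\frac{|1+e_\mu+e_{\zeta\mu}|^2-3}6\in\Big[-\frac12,1\Big].
\]
Since
\[
(1.12+1)\cdot0.0735+2\,(8.89+1.12)\cdot0.0735+87\cdot0.003\le1.9,
\]
we obtain $-0.95\le\re c_1\le1.9$. In view of \eqref{theta}, $\Theta\re c_1\le5.7$. By \eqref{s1}, the contribution of $\Gamma_1$ is at most $5.7\cdot0.00434\le0.0248$.

\noindent{\it Step 3.} The remaining frequencies. On the $n^{th}$ hexagon of $3\Gamma$, with $n\ge2$, we have $s\ge8n^2\ge32$. By \eqref{chi},
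\[
|c(\mu)|\le1.25+0.11\,s^{3/2}+0.003\,s^2\le s^2/40 .
\]
As $s^2e^{-s/2}$ is decreasing in this range, the total contribution is at most
\[
\frac1{40}\sum_{n\ge2}6n\cdot64n^4e^{-4n^2}\le10^{-4}.
\]
Adding the three steps, we get $\mathcal Q(\psi)\le-0.0007$.
\end{proof}

We can now build the domains. For $R>0$ such that no point of $\Gamma$ has modulus $R$, we consider
\[
\Sigma_R:=\big\{(z,y)\in\C^2\;:\;y^3=\sigma(z),\ |z|<R,\ y\ne0\big\}
\]
with the flat metric $|dz|^2$. It is a connected three-sheeted covering of $B_R\setminus\Gamma$, and its area is $3\pi R^2$.

\begin{theorem}\label{counter}
Let $\theta=0.985$. As $R\to\infty$, the number of indices $k$ with $\la_k(\Sigma_R)<4\theta$ is at least $(2+\theta-o(1))R^2$. Consequently, assertion (1) of Theorem \ref{main} holds.
\end{theorem}
\begin{proof}
\noindent{\it Step 1.} Localization. Fix $\eps>0$, let $n$ be the integer part of $(R-2)^2/(1+\eps)$, and let $f$ have degree less than $n$. For fixed $j$, the functions $\psi_j$ associated with different monomials $z^l$ are orthogonal on every circle centred at $0$. For $f=z^l$, $j\le2$ and $|z|^2\ge n$ they satisfy $|\psi_j|\le4|z|^{l+2}e^{-|z|^2/2}$. Hence
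\[
\frac{\int_{|z|>R-2}|\psi_j|^2}{\int_\C|\psi_0|^2}\le\max_{l<n}\frac{16}{l!}\int_{(1+\eps)n}^\infty\tau^{l+2}e^{-\tau}\,d\tau\le16(n+1)^2(1+\eps)^{n+2}e^{-\eps n}\longrightarrow0 .
\]
Here we used $e^{-\tau}\le e^{-\eps n}e^{-\tau/(1+\eps)}$ on the interval of integration.

Let $\eta\in C_c^\infty(B_R;[0,1])$ be equal to $1$ on $B_{R-2}$, with $|\nabla\eta|\le1$. Since $h$ and $\chi$ are bounded, \eqref{Dpsi} shows that $\mathcal Q(\eta\psi)=\mathcal Q(\psi)+o(1)\int|\psi_0|^2$, uniformly in $f$. By Lemma \ref{form}, for large $R$,
\begin{equation}\label{neg}
\mathcal Q(\eta\psi)<0\qquad\text{for all }f\ne0\text{ of degree less than }n .
\end{equation}

\noindent{\it Step 2.} Test functions on $\Sigma_R$. Set $u=\bar y\,e^{-|z|^2/2}\eta\psi$. This function is smooth and bounded on $\Sigma_R$, and it vanishes near $|z|=R$. Its Dirichlet integral is finite, because $\chi\in W^{1,4}_{loc}$ and $|\nabla y|=O(|z-\omega|^{-2/3})$ near $\omega\in\Gamma$. Using logarithmic cut-offs at the punctures, we see that $u$ is an $H^1$ limit of functions in $C^\infty_c(\Sigma_R)$. In particular it can be used in \eqref{minmax}, and an integration by parts gives $\int|\nabla u|^2=4\int|\partial u|^2$.

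Now $\partial u=-\bar y\,e^{-|z|^2/2}D(\eta\psi)$, and $|y|^2e^{-|z|^2}$ is a constant multiple of $h$. So \eqref{neg} provides an $n$-dimensional space $V$, all of whose nonzero elements satisfy
\begin{equation}\label{ray}
\int_{\Sigma_R}|\nabla u|^2<4\theta\int_{\Sigma_R}|u|^2 .
\end{equation}
The complex conjugate space $\overline V$ has the same property. So does the space $V_0$ spanned by the lifts of the Dirichlet eigenfunctions of $B_R$ with eigenvalue less than $4\theta$, which are admissible for the same reason. By Weyl's law, $\dim V_0=(\theta+o(1))R^2$.

The isometry $y\mapsto e^{2\pi i/3}y$ acts on $V$, $\overline V$ and $V_0$ by three different scalars. These spaces are therefore mutually orthogonal for both forms in \eqref{ray}, and \eqref{ray} holds on their direct sum. As $\eps$ is arbitrary, the first assertion is proved.

\noindent{\it Step 3.} Smooth domains. Since $3\theta/(2+\theta)<0.99$, for every large $k$ we can choose $R$, with $R^2\sim k/(2+\theta)$, such that
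\begin{equation}\label{strict}
\la_k(\Sigma_R)|\Sigma_R|<12\pi\theta R^2<0.99\cdot4\pi k .
\end{equation}
Remove from $\Sigma_R$ the points lying over small closed discs centred at $\Gamma\cap B_R$. By \eqref{minmax}, if their radius is small enough, the resulting smooth flat domain still satisfies $\la_k(\Om)|\Om|<0.99\cdot4\pi k$. Its perimeter is arbitrarily close to $6\pi R$. After rescaling to unit area the perimeter is close to $2\sqrt{3\pi}<7$, and we have the required three-sheeted domain.

Next, let $q(z)=\prod_{\omega\in\Gamma\cap B_R}(z-\omega)$. Near $\overline B_R$ we can write $\sigma=qe^{3\gamma}$ with $\gamma$ holomorphic. As the roots of $q$ are simple, the algebraic curve $\{(z,w):w^3=\rho^3q(z)\}$ is nonsingular for every $\rho>0$. Let $\Om_\rho$ be its part over $B_R$.

The map $(z,y)\mapsto(z,\rho ye^{-\gamma(z)})$ is a conformal bijection from $\Sigma_R$ onto $\Om_\rho$ minus finitely many points. It preserves Dirichlet integrals. It does not decrease $L^2$ norms, because the metric of $\Om_\rho$ is $|dz|^2+|dw|^2$. Thus $\la_k(\Om_\rho)\le\la_k(\Sigma_R)$. As $\rho\to0$, the area and the perimeter of $\Om_\rho$ tend to $3\pi R^2$ and $6\pi R$. We conclude by \eqref{strict} and a homothety of $\C^2$.
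\end{proof}

\begin{corollary}\label{ab}
For every sufficiently large $k$ there are a disc $B$, a finite set $Z\subset B$, and a closed form $A$ on $B\setminus Z$ with circulation $2\pi/3$ around each point of $Z$, such that $\la_k(B\setminus Z,A)|B|\le0.99\cdot4\pi k$.
\end{corollary}
\begin{proof}
Take $B=B_R$, $Z=\Gamma\cap B_R$ and $A=\frac13\,d\arg\sigma$. For $u\in V$, the function $v=uy/|y|$ depends only on $z$, and it satisfies $|v|=|u|$ and $|\nabla_Av|=|\nabla u|$. By \eqref{ray}, $\la_k(B\setminus Z,A)<4\theta$ for $k\le(1-o(1))R^2$, while $|B|=\pi R^2$ and $\theta<0.99$.
\end{proof}

\begin{remark}
By Theorem \ref{main}, if in \eqref{pb} the domains are allowed to overlap themselves, the infimum lies between $2\pi k$ and $0.99\cdot4\pi k$ for all large $k$. In this class, therefore, neither the disc nor any other fixed smooth domain is asymptotically optimal. We have not tried to optimize the constant $0.99$.
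\end{remark}

\end{document}
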